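\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\mm}{\mathbf m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\id}{id}
\setlist[enumerate,1]{label={\upshape(\roman*)}}
\numberwithin{equation}{section}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defi*}{Definition}
\newtheorem{defi}[thm]{Definition}

\title{Differentiability at infinity without pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Anosov flow on a closed manifold can be deformed, through Anosov flows, into a smooth bunched flow. In particular, it is orbit equivalent to a flow whose weak stable and weak unstable foliations are both $C^{1+\alpha}$. It follows that the action of the fundamental group of any closed negatively curved manifold on its boundary at infinity is topologically conjugate to a $C^{1+\alpha}$ action on the standard sphere. No pinching of the curvature is assumed.
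\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Y$ be a closed Riemannian $n$-manifold of negative sectional curvature, with universal cover $\widetilde Y$. Geodesic rays identify the boundary at infinity $\partial\widetilde Y$ with the unit tangent sphere at any point. Two such identifications differ by a H\"older homeomorphism (Anosov \cite{An}, Anderson--Schoen \cite{AS}). Hirsch and Pugh \cite{HP} obtained more when the curvature is pinched:

\begin{thm*}[Hirsch--Pugh]
If the curvature of $Y$ takes values in $(-4,-1]$, then the weak stable foliation of the geodesic flow is $C^1$. Hence $\partial\widetilde Y$ has a $C^1$ structure invariant under $\pi_1Y$.
\end{thm*}

The dynamical reason is \emph{bunching}. The derivative of the flow need not be conformal on the unstable bundle, but under pinching its distortion is smaller than the stable contraction. When bunching fails, low regularity is typical. Hasselblatt \cite{Ha} showed this for the invariant bundles of symplectic Anosov systems and of geodesic flows, and Hasselblatt--Wilkinson \cite{HW} found open sets of symplectic Anosov systems whose holonomies are not even Lipschitz. Nor can one always pass to a better metric: in every dimension $n\ge4$, Gromov--Thurston \cite{GT} constructed negatively curved manifolds with no metric satisfying a prescribed pinching.

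These results leave open a question that depends only on the group $\pi_1Y$:
\begin{quote}
\emph{Does $\partial\widetilde Y$ always carry some $\pi_1Y$-invariant differentiable structure?}
\end{quote}
Outside the pinched case, the answer is positive for locally symmetric spaces. It is also positive when $Y$ has a strictly convex projective structure, by Benoist \cite{Be}, and Kapovich \cite{Ka} found such structures on some Gromov--Thurston manifolds. These cases rest on a linear representation of the group. For general $Y$ we know of no earlier construction of an invariant structure of class $C^1$, or even Lipschitz.

The dynamical form of the question is whether every Anosov flow is orbit equivalent to one with $C^1$ weak foliations. In dimension three the weak foliations of a smooth Anosov flow are always $C^1$ \cite{HPS}. For suspensions over infranilmanifolds one can use the algebraic model (Manning \cite{Ma}). A general Anosov flow has no such model.

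\subsection{This paper}
We answer both questions affirmatively. Throughout, smooth means $C^\infty$, and flows are smooth and defined on closed connected manifolds. An Anosov flow with generator $X$ induces a linear flow $P^t$ on the normal bundle $TM/\R X=E^u\oplus E^s$. We write $\mm(A)=\|A^{-1}\|^{-1}$.

\begin{defi*}
An Anosov flow is \emph{bunched} if there is $t>0$ such that, at every point, the maps $A=P^t|E^u$ and $B=P^t|E^s$ satisfy
\[
\|B\|\,\frac{\|A\|}{\mm(A)}<1\qquad\text{and}\qquad \frac1{\mm(A)}\,\frac{\|B\|}{\mm(B)}<1 .
\]
\end{defi*}

Our main result says that this condition puts no restriction on the topological dynamics.

\begin{thmA}[Theorem \ref{t.main} and Corollary \ref{c.equiv}]\label{A}
Every Anosov flow $\varphi$ is joined by a path of Anosov flows to a bunched Anosov flow $\psi$. The two flows are orbit equivalent by a homeomorphism homotopic to the identity, and both weak foliations of $\psi$ are $C^{1+\alpha}$ for some $\alpha>0$.
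\end{thmA}

There is no assumption on dimension or transitivity. Applied to a geodesic flow, the construction gives the following.

\begin{thmA}[Theorem \ref{t.boundary}]\label{B}
Let $Y$ be a closed negatively curved $n$-manifold. The action of $\pi_1Y$ on $\partial\widetilde Y$ is topologically conjugate to an action on the standard sphere $\mathbb S^{n-1}$ by $C^{1+\alpha}$ diffeomorphisms, for some $\alpha>0$.
\end{thmA}

There is also a version in discrete time.

\begin{cor*}[Corollary \ref{c.diffeo}]
Every connected component of the space of smooth Anosov diffeomorphisms of a closed manifold contains a diffeomorphism whose stable and unstable bundles are $C^{1+\alpha}$ for some $\alpha>0$.
\end{cor*}

One cannot replace $C^{1+\alpha}$ by $C^2$ in Theorem \ref{A}. By Ghys \cite{Gh}, a three-dimensional Anosov flow with $C^2$ weak foliations is orbit equivalent to an algebraic flow, and the non-transitive flows of Franks--Williams \cite{FW} are not.

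\medskip

In general the flow cannot be made nearly conformal on both bundles at all points. We make it conformal on \emph{one of the two} bundles at each step, and let the choice depend on the point. On the chosen bundle, the expansion or contraction is made strong enough to compensate for the distortion of the other bundle. This is possible because of a pair of maps $p(x,y)$ and $q(x,y)$, at bounded distance from $x$ and $y$ respectively, such that at every point either $\partial_xp=0$ or $\partial_yq=0$ (Lemma \ref{l.pq}). They define a periodic diffeomorphism of Euclidean space. We insert it, at a very small scale, into long flow boxes in which all orbits spend most of their time, apart from time spent near finitely many periodic orbits.

Several tools come from earlier work. The cross form of a hyperbolic map goes back to Shilnikov; see Palis--Yoccoz \cite{PY}. Rokhlin towers are used to change Lyapunov exponents by Bochi \cite{Bo}, and along paths of Anosov diffeomorphisms by Bochi--Katok--Rodriguez Hertz \cite{BKR}. To treat all invariant measures at once we use the small boundary property of Lindenstrauss \cite{Li}, established for smooth flows by Burguet \cite{Bu}; we prove the form that we need. The treatment of short periodic orbits is a variant of Franks' lemma, as in Gourmelon \cite{Go}.

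\subsection*{Outline of the paper}
Section \ref{s.prelim} contains the linear estimates and the facts about Anosov flows that we use. The periodic model is built in Section \ref{s.model}. Section \ref{s.surgery} explains how to insert a diffeomorphism into a flow box while keeping the flow Anosov. We apply this a first time in Section \ref{s.periodic}, to make the short periodic orbits conformal. The long flow boxes are constructed in Section \ref{s.towers}, and Theorem \ref{A} is proved in Section \ref{s.bunching}. Section \ref{s.boundary} deals with the boundary at infinity.

\section{Preliminaries}\label{s.prelim}

We fix integers $u,s\ge1$, the unstable and stable dimensions, and put $r=u+s$.

\subsection{Linear maps in cross form}

A \emph{split space} is a direct sum $E=E^u\oplus E^s$ of Euclidean spaces of dimensions $u$ and $s$. We equip it with the norm $|v|=\max\{|v_u|,|v_s|\}$ and the cones
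\[
C^u=\{|v_s|\le|v_u|\},\qquad C^s=\{|v_u|\le|v_s|\}.
\]
Let $L:E\to E'$ be an isomorphism of split spaces whose block $E^u\to E'^u$ is invertible. The equation $v'=Lv$ can then be written in \emph{cross form}:
\begin{equation}\label{e.cross}
v_u=a\,v'_u+b\,v_s,\qquad v'_s=c\,v'_u+d\,v_s .
\end{equation}
The \emph{cross blocks} $a,b,c,d$ depend continuously on $L$, and $a$ and $d$ are invertible. For $0<\theta<1$ we call $L$ \emph{$\theta$-hyperbolic} if it has a cross form with $\|a\|+\|b\|\le\theta$ and $\|c\|+\|d\|\le\theta$.

\begin{lemma}\label{l.cones}
If $L$ is $\theta$-hyperbolic, then $L$ maps $C^u$ into $C^u$ and expands its vectors by at least $1/\theta$. The same holds for $L^{-1}$ and $C^s$.
\end{lemma}

\begin{proof}
By \eqref{e.cross}, both $|v_u|$ and $|v'_s|$ are at most $\theta\max\{|v'_u|,|v_s|\}$. If $v\in C^u$ is non-zero, then $|v_u|>\theta|v_s|$, so the maximum is $|v'_u|$. This gives the first claim, and the second is symmetric.
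\end{proof}

For a pair of isomorphisms $A,B$ of normed spaces, and for $L$ in cross form, define
\[
\beta(A,B)=\frac{\|B\|}{\mm(A)}\max\Big\{\|A\|,\frac1{\mm(B)}\Big\},
\qquad
\beta^\times(L)=\frac{\|a\|\,\|d\|}{\min\{\mm(a),\mm(d)\}} .
\]
Note that $\beta(A'A,B'B)\le\beta(A',B')\,\beta(A,B)$. The next lemma bounds $\beta$ on invariant subspaces of which we know only that they lie in the cones.

\begin{lemma}\label{l.beta}
Suppose that the cross blocks of $L$ have norm at most $1/10$. If $F^u,F^s\subset E$ are subspaces of dimensions $u,s$ with $F^u\subset C^u$ and $LF^s\subset C^s$, then
\[
\beta(L|F^u,L|F^s)\le2\beta^\times(L).
\]
\end{lemma}

\begin{proof}
Let $v'=Lv$. If $v\in F^u$, then $v,v'\in C^u$ by Lemma \ref{l.cones}, and \eqref{e.cross} gives $0.9|v_u|\le|av'_u|\le1.1|v_u|$. Hence
\[
\mm(L|F^u)\ge\frac{0.9}{\|a\|},\qquad \|L|F^u\|\le\frac{1.1}{\mm(a)} .
\]
If $v\in F^s$, then $v,v'\in C^s$ and $0.9|v'_s|\le|dv_s|\le1.1|v'_s|$. Hence
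\[
\|L|F^s\|\le\frac{\|d\|}{0.9},\qquad \mm(L|F^s)\ge\frac{\mm(d)}{1.1} .
\]
The lemma follows since $1.1/0.81<2$.
\end{proof}

\subsection{Anosov flows and bunching}

Let $X$ be a smooth nowhere vanishing vector field on a closed connected manifold $M$ of dimension $r+1$. Let $\varphi^t$ be its flow and $P^t$ the induced flow on $\NN=TM/\R X$. The flow is Anosov if and only if there is a $P^t$-invariant splitting $\NN=E^u\oplus E^s$ such that, for some $C,\lambda>0$,
\[
\|P^{-t}|E^u\|\le Ce^{-\lambda t},\qquad \|P^t|E^s\|\le Ce^{-\lambda t}\qquad(t\ge0);
\]
see Doering \cite{Do}. We then say that $X$ \emph{has exponent} $\lambda$. The splitting is automatically continuous. The preimages of $E^s$ and $E^u$ in $TM$ are the weak stable and weak unstable bundles, which are tangent to the weak foliations.

We use two standard facts; see \cite{An,FH}. First, an Anosov flow has finitely many periodic orbits below any given period, and they are hyperbolic. Second, it is structurally stable: every $C^1$-close vector field is Anosov, and there is a homeomorphism close to the identity that maps its oriented orbits to those of $X$. An orbit equivalence maps weak stable leaves to weak stable leaves.

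Write $\beta(P^t_z)=\beta(P^t|E^u_z,P^t|E^s_z)$. The flow is bunched if and only if $\sup_z\beta(P^t_z)<1$ for some $t>0$. By submultiplicativity this does not depend on the norms.

\begin{thm}[Hirsch--Pugh--Shub {\cite[\S3]{HPS}}, Hasselblatt \cite{Ha}]\label{t.HPS}
The weak stable and weak unstable bundles of a smooth bunched Anosov flow are $C^{1+\alpha}$ for some $\alpha>0$.
\end{thm}

This is the pointwise invariant section theorem (see also \cite{PSW}) for the Grassmann bundle of $\NN$. Near $E^u$ the map $P^t$ contracts the fibers by $\|B\|/\mm(A)$, while $\varphi^t$ contracts the base by no more than $\mm(B)$, up to constants. The bundle $E^s$ is treated by reversing time. Holonomies are then given by flows of $C^{1+\alpha}$ vector fields, so the weak foliations are $C^{1+\alpha}$ too.

To identify the smooth structure in Theorem \ref{B}, we keep track of one transversal. From now on $\Sigma\subset M$ is a fixed closed smooth submanifold of dimension $u$, possibly empty, transverse to the weak stable foliation of $X$.

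\begin{defi}\label{d.deform}
We say that $X$ \emph{can be deformed} to have a given property if every $C^0$-neighborhood of $X$ contains a path $(X_\tau)_{\tau\in[0,1]}$ of smooth Anosov vector fields, continuous in the $C^\infty$ topology, such that $X_0=X$, the field $X_1$ has the property, and $\Sigma$ is transverse to the weak stable foliation of $X_1$.
\end{defi}

Such deformations can be concatenated.

\subsection{Adapted metrics}

A periodic orbit of period $\ell$ through $z$ is \emph{conformal} if $P^\ell|E^u_z$ and $P^\ell|E^s_z$ are similarities for some Euclidean metrics.

\begin{lemma}\label{l.metric}
Suppose that $X$ has an exponent larger than $\lambda>0$. Let $O$ be a finite, possibly empty, union of conformal periodic orbits. There are continuous Euclidean metrics on $E^u$ and $E^s$, a constant $\Lambda>0$ and a continuous function $\kappa\le\Lambda$ on $M$ such that:
\begin{enumerate}
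\item for $t\ge0$, the singular values of $P^t|E^u$ and of $P^{-t}|E^s$ lie in $[e^{\lambda t},e^{\Lambda t}]$;
\item $\log\beta(P^t_z)\le\int_0^t\kappa(\varphi^{t'}z)\,dt'$ for all $z$ and all $t\ge0$;
\item $\kappa<-\lambda$ on $O$;
\item $T\Sigma$ projects into the cone $\{3|v_s|\le|v_u|\}$ of $\NN$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along $O$ choose continuous metrics for which every $P^t$ is a similarity on $E^u$ and on $E^s$. Extend them to continuous metrics $|\cdot|_0$ over $M$. Put
\[
|v|^2=\int_0^\infty e^{2\lambda t}|P^{\mp t}v|_0^2\,dt,
\]
with the upper sign on $E^u$ and the lower sign on $E^s$. The integrals converge uniformly, and
\[
\frac d{dt}\Big|_{t=0}\log|P^tv|=\pm\Big(\lambda+\frac{|v|_0^2}{2|v|^2}\Big).
\]
Let $\lambda^u_-(z)\le\lambda^u_+(z)$ be the extreme values of the expression in parentheses on $E^u_z$, and define $\lambda^s_\pm(z)$ in the same way. These four functions are continuous and larger than $\lambda$. Let $\Lambda$ be an upper bound for them and set
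\[
\kappa=\max\{\lambda^u_+,\lambda^s_+\}-\lambda^u_--\lambda^s_- .
\]
Integration gives (i) and (ii). Over $O$ the metrics $|\cdot|$ and $|\cdot|_0$ are proportional on each bundle, so there $\kappa=-\min\{\lambda^u_-,\lambda^s_-\}<-\lambda$.

Finally, the tangent spaces of $\Sigma$ project to graphs over $E^u$ with bounded slope. Multiplying the metric on $E^u$ by a large constant gives (iv) and does not affect (i)--(iii).
\end{proof}

We call these \emph{adapted metrics of rate $\lambda$}. They make each fiber of $\NN$ a split space.

\section{A periodic model that is conformal on one side}\label{s.model}

The purpose of this section is to modify a strongly hyperbolic linear map, by a bounded periodic displacement, so that $\beta^\times$ becomes small everywhere. The amount of hyperbolicity required must not depend on the distortion of the linear map.

\begin{prop}\label{p.model}
There is $R=R(u,s)\ge20$ with the following property. Let $\eps>0$, and let $A$ and $B$ be positive diagonal matrices of sizes $u$ and $s$ such that the eigenvalues of $A^{-1}$ and of $B$ lie in $[\eps,1/R]$. Then there is a smooth family $(F_\sigma)_{\sigma\in[0,1]}$ of diffeomorphisms of $\R^u\times\R^s$, commuting with a lattice of translations and with $F_0=\id$, such that at every point the map $L=(A\oplus B)\circ DF_\sigma$ satisfies:
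\begin{enumerate}
\item $L$ has a cross form whose blocks have norm at most $1/20$;
\item $\beta^\times(L)\le1/(400\eps)$;
\item $\beta^\times(L)\le1/20$ if $\sigma=1$.
\end{enumerate}
\end{prop}

\subsection{Two families of staircases}

\begin{lemma}\label{l.pq}
There are smooth maps $p:\R^u\times\R^s\to\R^u$ and $q:\R^u\times\R^s\to\R^s$ such that:
\begin{enumerate}
\item $p(x,y)-x$ and $q(x,y)-y$ are $\Z^r$-periodic;
\item $\partial_xp$ and $\partial_yq$ are diagonal matrices with non-negative entries;
\item at every point, $\partial_xp=0$ or $\partial_yq=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal A$ be an alphabet with $us+1$ letters, and let $\mathcal B=\mathcal A^s$ be the set of words $\mathsf w=(\mathsf w_1,\dots,\mathsf w_s)$. A list $\mathsf W=(\mathsf w^1,\dots,\mathsf w^u)\in\mathcal B^u$ uses at most $us$ letters. Choose a letter $l(\mathsf W)$ that occurs in none of its words.

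For each of the two index sets $\mathcal A$ and $\mathcal B$ separately, and for each index $k$, choose:
\begin{itemize}
\item[-] a set $I_k\subset\R$, the preimage of a non-degenerate closed arc of $\R/\Z$, the arcs being pairwise disjoint;
\item[-] a smooth non-decreasing function $\zeta_k:\R\to\R$ with $\zeta_k(t+1)=\zeta_k(t)+1$, whose derivative vanishes outside $I_k$;
\item[-] a smooth $1$-periodic function $\omega_k\ge0$, equal to $1$ on $I_k$, with $\sum_k\omega_k=1$.
\end{itemize}
For indices $k,k'$ in the same set we then have
\begin{equation}\label{e.read}
t\in I_k\ \text{ and }\ \omega_{k'}(t)>0\quad\Longrightarrow\quad k'=k .
\end{equation}
Define the coordinates of $p$ and $q$ by
\[
p_i(x,y)=\sum_{\mathsf w\in\mathcal B}\ \prod_{j=1}^s\omega_{\mathsf w_j}(y_j)\cdot\zeta_{\mathsf w}(x_i),
\qquad
q_j(x,y)=\sum_{\mathsf W\in\mathcal B^u}\ \prod_{i=1}^u\omega_{\mathsf w^i}(x_i)\cdot\zeta_{l(\mathsf W)}(y_j).
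\]
The products are periodic partitions of unity, in $y$ and in $x$ respectively. This gives (i) and (ii).

Suppose that $\partial p_i/\partial x_i$ and $\partial q_j/\partial y_j$ are both non-zero at some point. The first condition gives a word $\mathsf w$ with $x_i\in I_{\mathsf w}$ and $\omega_{\mathsf w_j}(y_j)>0$. The second gives a list $\mathsf W$ with $y_j\in I_{l(\mathsf W)}$ and $\omega_{\mathsf w^i}(x_i)>0$. By \eqref{e.read}, $\mathsf w^i=\mathsf w$ and $\mathsf w_j=l(\mathsf W)$. So $l(\mathsf W)$ occurs in a word of $\mathsf W$, contrary to its choice. This proves (iii).
\end{proof}

\subsection{Proof of Proposition \ref{p.model}}

Let $K\ge1$ bound the norms of $\partial_xp$, $\partial_yp$, $\partial_xq$ and $\partial_yq$, and put $R=20K$. The diagonal entries of $\eps A$ and $\eps B^{-1}$ lie in $(0,1]$. Set
\[
p_\sigma=x+\sigma(I-\eps A)(p-x),\qquad q_\sigma=y+\sigma(I-\eps B^{-1})(q-y).
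\]
Each diagonal entry of $\partial_xp_\sigma$ is a convex combination of $1$ and of an entry of $\partial_xp$, with positive weight on $1$. The same holds for $\partial_yq_\sigma$. It follows that
\[
\Phi_\sigma(x,y)=(p_\sigma(x,y),y)\qquad\text{and}\qquad\Psi_\sigma(x,y)=(x,q_\sigma(x,y))
\]
are diffeomorphisms commuting with $\Z^r$. Moreover, the four partial derivatives of $p_\sigma$ and $q_\sigma$ have norm at most $K$. Let $\Delta=(A\oplus B)^{1/2}$ and
\[
F_\sigma=\Delta^{-1}\circ\Psi_\sigma\circ\Phi_\sigma^{-1}\circ\Delta .
\]
This map commutes with the lattice $\Delta^{-1}\Z^r$, and $F_0=\id$.

The cross blocks of $D\Psi_\sigma\circ(D\Phi_\sigma)^{-1}$ are $\partial_xp_\sigma$, $\partial_yp_\sigma$, $\partial_xq_\sigma$, $\partial_yq_\sigma$, all evaluated at one point. Therefore those of $L=\Delta\circ D\Psi_\sigma\circ(D\Phi_\sigma)^{-1}\circ\Delta$ are
\begin{align*}
a&=A^{-1/2}(\partial_xp_\sigma)A^{-1/2},& b&=A^{-1/2}(\partial_yp_\sigma)B^{1/2},\\
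c&=B^{1/2}(\partial_xq_\sigma)A^{-1/2},& d&=B^{1/2}(\partial_yq_\sigma)B^{1/2}.
\end{align*}
Each has norm at most $K/R=1/20$, which is (i). The blocks $a$ and $d$ are diagonal:
\begin{align*}
a&=(1-\sigma)A^{-1}+\sigma\big(\eps I+(A^{-1}-\eps I)\,\partial_xp\big),\\
d&=(1-\sigma)B+\sigma\big(\eps I+(B-\eps I)\,\partial_yq\big).
\end{align*}
Hence $\mm(a),\mm(d)\ge\eps$, which gives (ii). If $\sigma=1$, Lemma \ref{l.pq}(iii) shows that $a=\eps I$ or $d=\eps I$. In both cases $\|a\|\,\|d\|\le\eps/20$, and (iii) follows.\qed

\section{Surgery along towers}\label{s.surgery}

We now describe how to insert diffeomorphisms into the flow. Fix an Anosov vector field $X$ with adapted metrics of rate $\lambda$, and let $\Lambda$ be as in Lemma \ref{l.metric}.

A \emph{transverse disc} is a smoothly embedded open $r$-disc $D\subset M$ transverse to $X$. We identify $T_wD$ with $\NN_w$.

\begin{defi}
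A \emph{tower} with \emph{base} $U$ and \emph{height} $T>0$ is a set $\TT=\varphi^{(0,T)}(U)$, where $U$ is open and relatively compact in a transverse disc and $(w,t)\mapsto\varphi^t(w)$ is injective on $U\times(0,T)$.
\end{defi}

A tower is open in $M$, and $(w,t)$ are coordinates on it in which $X=\partial_t$.

Consider finitely many disjoint towers. Choose $\delta>0$ smaller than all the heights, with $e^{2\Lambda\delta}\le2$. Choose a smooth function $\vartheta:[0,\infty)\to[0,1]$ equal to $1$ near $0$ and to $0$ on $[\delta,\infty)$. Suppose that, for every base $U$ and every small $\rho>0$, we are given a smooth family $G_\sigma=G^\rho_\sigma$, $\sigma\in[0,1]$, of diffeomorphisms of $U$ with $G_0=\id$. We assume:
\begin{enumerate}[label={\upshape(S\arabic*)}]
\item The maps $G_\sigma$ are the identity outside a compact set independent of $\sigma$ and $\rho$. As $\rho\to0$, the derivative $\partial_\sigma G_\sigma$ tends to $0$ uniformly and $(DG_\sigma)^{-1}$ stays bounded.
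\item There is $\nu\in(0,\lambda]$ such that, for each tower and all $w\in U$ and $\sigma\in[0,1]$, the map $P^T\circ D_wG_\sigma:\NN_w\to\NN_{\varphi^T(G_\sigma w)}$ is $e^{-\nu T}$-hyperbolic.
\end{enumerate}
For $\tau\in[0,1]$ let $X^\rho_\tau$ be equal to $X$ outside the towers, and in each tower put
\[
X^\rho_\tau(w,t)=\partial_t-\tau\vartheta'(t)\,(D_wG_\sigma)^{-1}\partial_\sigma G_\sigma(w),\qquad\sigma=\tau\vartheta(t).
\]
This is a smooth path of vector fields starting at $X$. They differ from $X$ only on a fixed compact subset of the towers. By (S1), $X^\rho_\tau\to X$ in the $C^0$ topology as $\rho\to0$, uniformly in $\tau$.

Inside a tower, $G_{\tau\vartheta(t)}(w)$ is constant along the orbits of $X^\rho_\tau$. An orbit that enters at $w\in U$ therefore leaves at $\varphi^T(G_\tau w)$, after time $T$. We call this orbit segment a \emph{passage}. It acts on normal spaces by $P^T\circ D_wG_\tau$.

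\begin{prop}\label{p.surgery}
Assume \textup{(S1)} and \textup{(S2)}. For small $\rho$ and all $\tau$:
\begin{enumerate}
\item $X^\rho_\tau$ is Anosov with exponent $\nu$;
\item outside the towers, its unstable and stable spaces lie in the cones $C^u$ and $C^s$ of $X$;
\item its weak stable foliation is transverse to $\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $M_0$ be the complement of the towers. Every orbit visits $M_0$ with bounded gaps. An orbit segment with endpoints in $M_0$ is a finite concatenation of passages and of segments of $\varphi$ contained in $M_0$. By (S2) and Lemma \ref{l.metric}(i), a piece of duration $t>0$ acts by an $e^{-\nu t}$-hyperbolic map. So Lemma \ref{l.cones} applies to every piece.

For $z\in M_0$ let $F^s_z\subset\NN_z$ be the subspace of vectors with bounded forward orbit. A non-zero vector of $C^u$ grows, so the forward images of $F^s_z$ over $M_0$ stay in $C^s$. Conversely, a vector whose forward images over $M_0$ stay in $C^s$ decays at rate $\nu$. The backward images of the cones $C^s$ are nested, and each contains an $s$-dimensional subspace. By compactness of the Grassmannian so does their intersection. Hence $\dim F^s_z=s$.

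Reversing time gives a $u$-dimensional subspace $F^u_z\subset C^u$. Its non-zero vectors grow in the future, so $\NN_z=F^u_z\oplus F^s_z$. Transporting these spaces along the passages proves (i) and (ii).

We turn to (iii). At points of $M_0$ it follows from (ii) and Lemma \ref{l.metric}(iv). The same holds at tower points $(w,t)$ with $t\ge\delta$, since the rest of the passage is unchanged and negative times of $P$ preserve $C^s$.

Let $t<\delta$. The new weak stable space at $(w,t)$ is $\R X^\rho_\tau\oplus F$, with $F$ tangent to the slice $\varphi^t(U)$. Write $F=D\varphi^t(F_0)$ with $F_0\subset T_wU$. The map $P^T\circ D_wG_{\tau\vartheta(t)}$ sends $F_0$ to the stable space at the exit point, so $F_0\subset C^s$ by (S2). By the choice of $\delta$, the space $F$ projects into the cone $\{|v_u|\le2|v_s|\}$ of $TM/\R X$. Thus $\R X\oplus F$ is transverse to $\Sigma$. Over the compact set outside which $X^\rho_\tau=X$, the $s$-planes tangent to the slices and projecting into this cone form a compact family. Transversality therefore persists when $X$ is replaced by $X^\rho_\tau$, for small $\rho$.
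\end{proof}

To produce the maps $G_\sigma$ we use the following remark. A local diffeomorphism of $\R^r$ that is the identity outside a compact set is proper, hence a diffeomorphism. It preserves every open set containing that compact set.

\section{Conformality on short periodic orbits}\label{s.periodic}

A tower of height greater than $N$ cannot meet a periodic orbit of period at most $N$, so these orbits must be treated first. In doing so we must keep an exponent that does not depend on $N$.

\begin{prop}\label{p.periodic}
Suppose that $X$ has exponent $4\lambda$, and let $N>0$ be such that $\varphi^N$ has no fixed point. Then $X$ can be deformed so that it has exponent $2\lambda$ and all its periodic orbits of period at most $N$ are conformal.
\end{prop}

\begin{proof}
Take adapted metrics of rate $3\lambda$, with no conformal orbit prescribed. Let $O$ be the union of the periodic orbits of period at most $N$. On each of them pick a point $z$ and a small transverse disc $U$ with $U\cap O=\{z\}$. For small $T>0$ these discs are the bases of disjoint towers of height $T$. Identify $U$ with a ball of $\NN_z$, by a chart whose derivative at $z$ is the identity.

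Let $A\oplus B$ be the return map of $P^t$ on $\NN_z=E^u_z\oplus E^s_z$. Define symmetric maps $H^u\ge0$ and $H^s\le0$ by
\[
e^{H^u}=\|A\|\,(A^*A)^{-1/2},\qquad e^{H^s}=\mm(B)\,(B^*B)^{-1/2},
\]
and put $H=H^u\oplus H^s$. Then $Ae^{H^u}$ is an expanding similarity and $Be^{H^s}$ is a contracting one.

Let $\chi_0:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. With $\|w\|$ the Euclidean norm, set
\[
\chi(w)=\chi_0\big(\rho\log(\rho/\|w\|)\big),\qquad G_\sigma(w)=e^{\sigma\chi(w)H}w .
\]
The function $\chi$ equals $1$ near $0$, vanishes for $\|w\|\ge\rho$, and satisfies $\|w\|\,\|d_w\chi\|=O(\rho)$. Therefore
\[
D_wG_\sigma=e^{\sigma\chi(w)H}+O(\rho),\qquad\partial_\sigma G_\sigma=O(\rho).
\]
For small $\rho$ the maps $G_\sigma$ are diffeomorphisms satisfying (S1).

Because of the signs of $H^u$ and $H^s$, the maps $P^T_z\circ e^{\sigma H}$, $\sigma\in[0,1]$, are $e^{-3\lambda T}$-hyperbolic. On the ball $\|w\|\le\rho$, the maps $P^T\circ D_wG_\sigma$ approach this compact family as $\rho\to0$. Outside the ball they equal $P^T$. So (S2) holds with $\nu=2\lambda$, and Proposition \ref{p.surgery} applies.

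Since $G_\sigma(0)=0$, every orbit in $O$ is a periodic orbit of $X^\rho_\tau$, with the same period. For $\tau=1$ its return map is $(A\oplus B)e^H$, so it is conformal.

It remains to exclude new short orbits. For small $\rho$ the time-$N$ map of $X^\rho_\tau$ is uniformly close to $\varphi^N$, by Gronwall's inequality, so it has no fixed point for any $\tau$. The number of periodic orbits of $X^\rho_\tau$ of period at most $N$ is then locally constant in $\tau$. Indeed, each such orbit has period less than $N$ and persists. Conversely, such orbits for nearby parameters accumulate on such orbits for $\tau$. They coincide with the continuations of the latter by the implicit function theorem, as no iterate of a hyperbolic return map has eigenvalue $1$. Hence $X^\rho_1$ has no periodic orbit of period at most $N$ outside $O$.
\end{proof}

\section{Towers of almost full measure}\label{s.towers}

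In this section we build towers that are large for all invariant measures simultaneously. Let $\varphi$ be an Anosov flow and $\mathcal M$ the compact space of its invariant probability measures.

A set $Z\subset M$ is \emph{negligible} if $\varphi^\R(Z)$ is null for every $\mu\in\mathcal M$. An open relatively compact subset of a transverse disc is \emph{regular} if its boundary in the disc is negligible. A tower is \emph{regular} if its base is. Transverse discs are null for invariant measures, so the boundary of a regular tower is null for every $\mu\in\mathcal M$.

\begin{prop}\label{p.towers}
Let $N,\eta>0$, and let $V$ be an open set containing all periodic orbits of period at most $N$. There are finitely many disjoint regular towers $\TT_j$, with heights in $[N,2N]$, such that
\[
\mu\Big(V\cup\bigcup_j\TT_j\Big)>1-\eta\qquad\text{for every }\mu\in\mathcal M .
\]
\end{prop}

We will use twice the following consequence of compactness. It holds because $\mu\mapsto\mu(W)$ is lower semicontinuous when $W$ is open.

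\begin{lemma}\label{l.dini}
Let $W_1\subset W_2\subset\cdots$ be open sets with $\mu(\bigcup_kW_k)>1-\eta$ for every $\mu\in\mathcal M$. Then there is $k$ such that $\mu(W_k)>1-\eta$ for every $\mu\in\mathcal M$.\qed
\end{lemma}

\subsection{Negligible boundaries}

If $D,D'$ are transverse discs, the set $\{(w,t)\in D\times\R:\varphi^t(w)\in D'\}$ is a countable union of graphs of smooth functions $t(w)$, defined on open subsets of $D$. We call these functions \emph{transit times}, and the maps $w\mapsto\varphi^{t(w)}(w)$ \emph{transit maps}.

\begin{lemma}\label{l.generic}
Let $D$ be a transverse disc, identified with the unit ball of $\R^r$, and let $g$ be a smooth function on an open subset of $D$. For Lebesgue almost every polynomial $f$ of degree at most $r$, the set $\{f=g\}$ is negligible.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the space of these polynomials. Evaluation at $r+1$ distinct points maps $\mathcal P$ onto $\R^{r+1}$. Fix transit maps $h_1,\dots,h_r$ from $D$ to itself. Consider the open set of $w$ for which $w,h_1(w),\dots,h_r(w)$ are distinct points of the domain of $g$. The pairs $(w,f)$ such that $f=g$ at these $r+1$ points form a manifold of dimension $\dim\mathcal P-1$. Its projection to $\mathcal P$ has measure zero.

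There are countably many choices of the $h_i$, and countably many periodic points in $D$. So, for almost every $f$, the set $Z=\{f=g\}$ contains no periodic point and at most $r$ points of any orbit. Every orbit then spends a total time at most $r$ in the $\sigma$-compact set $\varphi^{[0,1]}(Z)$. By Fubini's theorem this set is null for every invariant probability measure, and hence so is $\varphi^\R(Z)$.
\end{proof}

Take $g(w)=\|w-w_0\|^2-e^2$, with $e>0$ small, and then $f$ small. The sets $\{g<f\}$ show that every point $w_0\in D$ has arbitrarily small regular neighborhoods. If $U,U'\subset D$ are regular, so are $U\cap U'$ and $U\setminus\overline{U'}$. This gives:

\begin{cor}\label{c.refine}
Let $U\subset D$ be regular, and let an open cover of $\overline U$ in $D$ be given. Up to a negligible set, $U$ is a finite disjoint union of regular subsets, each contained in a member of the cover.\qed
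\end{cor}

\subsection{Proof of Proposition \ref{p.towers}}

We first construct a section with long return times. Every point of $M\setminus V$ lies in a transverse disc $D$ with $\varphi^t(D)\cap D=\emptyset$ for $0<t\le N$. By compactness there are finitely many such discs $D_1,\dots,D_J$ and regular sets $B_j\subset D_j$ such that every orbit meeting $M\setminus V$ meets some $B_j$.

By Lemma \ref{l.generic} we can choose polynomials $f_j:D_j\to(0,1)$ such that the set $\{|t(w)|=N+f_j(w)\}$ is negligible for each of the countably many transit times from $D_j$ to the discs $D_i$. Put
\[
S_j=\big\{w\in B_j:\ \varphi^t(w)\notin\overline{B_i}\ \text{ whenever } i<j\text{ and }|t|\le N+f_j(w)\big\},
\qquad S=\bigcup_jS_j .
\]
The set $S_j$ is open in $D_j$. If $w\in B_j$ lies on its boundary, then $\varphi^t(w)\in\overline{B_i}$ for some $i<j$ and $|t|\le N+f_j(w)$. We must have $\varphi^t(w)\in\partial B_i$ or $|t|=N+f_j(w)$, since otherwise a neighborhood of $w$ would miss $S_j$. Hence $S_j$ is regular. Let $Z$ be the union of the orbits that meet some $\partial B_j$ or $\partial S_j$; it is negligible.

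By construction the $S_j$ are disjoint, and successive visits of an orbit to $S$ are more than $N$ apart. An orbit outside $Z$ that meets $M\setminus V$ also meets $S$: consider the least $j$ for which it meets $\overline{B_j}$.

Let $\ell(w)\in(N,\infty]$ be the first return time of $w\in S$ to $S$. Suppose that $w\in S_j\setminus Z$ and $\ell(w)<\infty$. The orbit of $w$ avoids $\overline S$ between the two visits, so $\ell$ is finite near $w$ and continuous at $w$. We can therefore cover the set of these points by countably many regular subsets of the $S_j$, on each of which $\sup\ell\le(1+\eta)\inf\ell<\infty$. Remove from each the closures of the earlier ones in the same disc. We get disjoint regular sets $U_1,U_2,\dots$ that cover the same points up to a negligible set.

Put $\ell_k=\inf_{U_k}\ell\ge N$. The sets $\varphi^{(0,\ell_k)}(U_k)$ are disjoint towers, because a point $\varphi^t(w)$ with $0<t<\ell(w)$ determines $w$ as its last visit to $S$.

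Let $\mu\in\mathcal M$ be ergodic with $\mu(V)<1$. Almost every orbit meets $S$. By recurrence it does so at arbitrarily large positive and negative times, and all these visits lie in $\bigcup_kU_k$. By the ergodic theorem the towers have total measure at least $1/(1+\eta)$. It follows that the union of $V$ and the towers has measure at least $1/(1+\eta)>1-\eta$ for every ergodic measure, and hence for every $\mu\in\mathcal M$.

Finally, cut the $k$-th tower into $\lfloor\ell_k/N\rfloor$ towers of equal height. This height lies in $[N,2N]$, the new bases are regular, and only null sets are removed. By Lemma \ref{l.dini}, finitely many of the resulting towers suffice.\qed

\section{From towers to bunching}\label{s.bunching}

We can now prove the main result.

\begin{thm}\label{t.main}
Every Anosov vector field can be deformed, in the sense of Definition \ref{d.deform}, to be bunched.
\end{thm}

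The proof occupies the next three subsections. The order of the choices matters: first $N$, then the metrics and $\eta$, then the towers, and last the scale $\rho$.

\subsection{Choice of constants}

Let $4\lambda$ be an exponent of the given field, and let $R$ be as in Proposition \ref{p.model}. Choose $N\ge1$ such that $e^{\lambda N}\ge R$ and the time-$N$ map has no fixed point. The latter condition excludes only countably many values.

Apply Proposition \ref{p.periodic}, and denote the deformed field again by $X$ and its flow by $\varphi$. It has exponent $2\lambda$, and the union $O$ of its periodic orbits of period at most $N$ consists of conformal orbits. Lemma \ref{l.metric}, applied to $O$, gives adapted metrics of rate $\lambda$, a constant $\Lambda$ and a function $\kappa$. Put
\[
V=\{\kappa<-\lambda\}\supset O,\qquad\eps=e^{-2\Lambda N},\qquad\nu=\frac1{2N},\qquad C=2\Lambda+1 .
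\]
Since $\lambda N\ge\log20$, we have $\nu\le\lambda$. Choose $\eta>0$ with
\begin{equation}\label{e.eta}
-\nu(1-\eta)+C\eta<0,
\end{equation}
and take the towers given by Proposition \ref{p.towers}.

\subsection{Inserting the model}

Consider one of the towers, with base $U\subset D$ and height $T\in[N,2N]$, and a point $z\in\overline U$. In suitable orthonormal bases of $E^u$ and $E^s$ at $z$ and at $\varphi^T(z)$, we have $P^T_z=A\oplus B$ with $A$ and $B$ positive and diagonal. By Lemma \ref{l.metric}(i) the eigenvalues of $A^{-1}$ and $B$ lie in $[\eps,1/R]$. Let $F_\sigma$ be given by Proposition \ref{p.model}. Choose a chart of $D$ centered at $z$, with values in $\NN_z=\R^u\times\R^s$, whose derivative at $z$ is the identity.

By periodicity, the derivatives of the maps $F_\sigma$ form a compact set of invertible matrices. The splitting, the metrics and $P^T$ are continuous. Hence there are a neighborhood $\Omega_z\subset D$ of $z$ and a number $\gamma_z>0$ with the following property. Let $w,w'\in\Omega_z$, and let $J:T_wD\to T_{w'}D$ be a linear map whose matrix in the chart is within $\gamma_z$ of a value of $DF_\sigma$. Then $L=P^T\circ J$ has cross blocks of norm less than $1/10$, and
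\begin{equation}\label{e.open}
\beta^\times(L)<1/\eps,\qquad\beta^\times(L)<1/10\ \text{ if }\sigma=1 .
\end{equation}
By Corollary \ref{c.refine} we may subdivide the towers so that each base lies in some $\Omega_z$. The conclusion of Proposition \ref{p.towers} still holds. Call the resulting towers $\TT_j$, with bases $U_j$ and heights $T_j$.

The boundaries of the $\TT_j$ are null. So, by Lemma \ref{l.dini}, there are open sets $U'_j$ with compact closure in $U_j$ such that the open set
\[
W=\Big(V\setminus\bigcup_j\overline{\TT_j}\Big)\cup\bigcup_j\varphi^{(0,T_j)}(U'_j)
\]
satisfies
\begin{equation}\label{e.W}
\mu(W)>1-\eta\qquad\text{for every }\mu\in\mathcal M .
\end{equation}

Let $\chi_j:U_j\to[0,1]$ be smooth, compactly supported, and equal to $1$ on a neighborhood of $\overline{U'_j}$. Using the chart and the model attached to $U_j$, define
\[
G_\sigma(w)=\rho\,F_{\sigma\chi_j(w)}(w/\rho).
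\]
This is the identity where $\chi_j=0$. As $F_\sigma-\id$ is periodic, we have, uniformly,
\[
G_\sigma-\id=O(\rho),\qquad\partial_\sigma G_\sigma=O(\rho),\qquad D_wG_\sigma=D_{w/\rho}F_{\sigma\chi_j(w)}+O(\rho).
\]
For small $\rho$, the $G_\sigma$ are thus diffeomorphisms of $U_j$ satisfying (S1). The maps $P^{T_j}\circ D_wG_\sigma$ have cross blocks of norm less than $1/10$, and they satisfy \eqref{e.open} with $\sigma\chi_j(w)$ in place of $\sigma$. In particular they are $\frac15$-hyperbolic. Since $\frac15<e^{-1}\le e^{-\nu T_j}$, condition (S2) holds.

By Proposition \ref{p.surgery}, it only remains to show that $X^\rho_1$ is bunched for small $\rho$.

\subsection{The estimate along orbits}

Let $\psi_\rho$ be the flow of $X^\rho_1$ and $Q^t_\rho$ the induced flow on its normal bundle. Define
\[
k=-\nu\ \text{ on }W,\qquad k=C\ \text{ on }M\setminus W .
\]
This function is upper semicontinuous. By \eqref{e.eta} and \eqref{e.W},
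\begin{equation}\label{e.negative}
\int k\,d\mu<0\qquad\text{for every }\mu\in\mathcal M .
\end{equation}

\begin{lemma}\label{l.estimate}
For every small $\rho$, and any continuous norm on the normal bundle of $X^\rho_1$, there is a constant $C_\rho$ such that
\[
\log\beta(Q^t_{\rho,z})\le C_\rho+\int_0^tk(\psi_\rho^{t'}z)\,dt'\qquad\text{for all }z\in M,\ t\ge0 .
\]
\end{lemma}

\begin{proof}
A change of norms, or of the endpoints by a bounded time, only affects $C_\rho$. We may therefore use the max norms of the adapted metrics and assume that both endpoints lie outside the towers. By submultiplicativity it suffices to prove the inequality, without the constant, for each passage and for each segment outside the towers. At the endpoints of these pieces the invariant spaces of $\psi_\rho$ lie in the cones, by Proposition \ref{p.surgery}(ii).

\emph{A segment outside the towers.} Here $Q^t_\rho=P^t$. The projections of the new invariant spaces onto $E^u$ and $E^s$ are isometries, and they commute with $P^t$. So Lemma \ref{l.metric}(ii) bounds $\log\beta$ by the integral of $\kappa$. A point of the segment that lies in $W$ lies in $V$, where $\kappa<-\lambda\le-\nu$. Elsewhere $\kappa\le\Lambda\le C$. Thus $\kappa\le k$ along the segment.

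\emph{A passage through $\TT_j$ that meets $W$.} Along a passage the coordinate $w$ changes by $O(\rho)$. So for small $\rho$ this passage enters at a point where $\chi_j=1$. Lemma \ref{l.beta} and \eqref{e.open} give $\beta\le1/5$. Hence $\log\beta\le-1\le-\nu T_j$, which is at most the integral of $k$.

\emph{A passage through $\TT_j$ that misses $W$.} Lemma \ref{l.beta} and \eqref{e.open} give $\beta\le2/\eps$. Hence $\log\beta\le1+2\Lambda N\le CT_j$, which is the integral of $k$.
\end{proof}

Suppose that $\psi_{\rho_i}$ is not bunched for some sequence $\rho_i\to0$. Choose $t_i\to\infty$ with $C_{\rho_i}/t_i\to0$. There are points $z_i$ with $\beta(Q^{t_i}_{\rho_i,z_i})\ge1$. Let $\mu_i$ be the normalized time measure on the orbit segment $\psi_{\rho_i}^{[0,t_i]}(z_i)$. After extraction, $\mu_i$ converges to a probability measure $\mu$.

For every smooth function $f$ we have $\int X^{\rho_i}_1f\,d\mu_i=O(1/t_i)$. Since $X^{\rho_i}_1\to X$ uniformly, $\int Xf\,d\mu=0$. Hence $\mu\in\mathcal M$. On the other hand, upper semicontinuity and Lemma \ref{l.estimate} give
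\[
\int k\,d\mu\ge\limsup_i\int k\,d\mu_i\ge0 .
\]
This contradicts \eqref{e.negative} and proves Theorem \ref{t.main}.\qed

\subsection{Consequences for the invariant foliations}

\begin{cor}\label{c.equiv}
Every Anosov flow is orbit equivalent, by a homeomorphism homotopic to the identity, to a bunched Anosov flow $\psi$ whose weak foliations are $C^{1+\alpha}$ for some $\alpha>0$. The weak stable foliation of $\psi$ can be taken transverse to $\Sigma$.
\end{cor}

\begin{proof}
Let $\psi$ be the endpoint of the path given by Theorem \ref{t.main}. Theorem \ref{t.HPS} gives the regularity. The path is covered by finitely many neighborhoods given by structural stability. Composing the corresponding orbit equivalences, each homotopic to the identity, gives the homeomorphism.
\end{proof}

\begin{cor}\label{c.diffeo}
Every smooth Anosov diffeomorphism $f$ of a closed connected manifold is joined by a path of smooth Anosov diffeomorphisms to one whose stable and unstable bundles are $C^{1+\alpha}$ for some $\alpha>0$.
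\end{cor}

\begin{proof}
Apply Theorem \ref{t.main} to the suspension of $f$. Take the path so $C^0$-close to the suspension field that every $X_\tau$ is transverse to the fibers of the mapping torus. The return maps to one fiber form a path of Anosov diffeomorphisms starting at $f$. The invariant bundles of the last one are the intersections of the weak bundles of $X_1$ with the tangent bundle of the fiber. They are $C^{1+\alpha}$ by Theorem \ref{t.HPS}.
\end{proof}

\section{The action on the sphere at infinity}\label{s.boundary}

We finish with negatively curved manifolds. Here the boundary at infinity is the space of weak stable leaves, and we give it the transverse structure of the bunched flow.

\begin{thm}\label{t.boundary}
Let $Y$ be a closed connected smooth Riemannian manifold of dimension $n\ge2$ and negative sectional curvature, and let $\Gamma=\pi_1Y$. There are $\alpha>0$ and a homeomorphism $\partial\widetilde Y\to\mathbb S^{n-1}$ that conjugates the action of $\Gamma$ to an action by $C^{1+\alpha}$ diffeomorphisms of the standard sphere. This action is expanding: for every $\xi\in\mathbb S^{n-1}$ there is $\gamma\in\Gamma$ with $\mm(D_\xi\gamma)>1$.
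\end{thm}

\begin{proof}
The geodesic flow on $M=T^1Y$ is Anosov, with $u=s=n-1$. Let $\widehat M=T^1\widetilde Y$, and let $e:\widehat M\to\partial\widetilde Y$ be the forward endpoint map. Together with the footpoint it identifies $\widehat M$ homeomorphically with $\widetilde Y\times\partial\widetilde Y$. The fibers of $e$ are the lifted weak stable leaves. Let $\Sigma\subset M$ be a unit tangent sphere; it is transverse to the weak stable foliation. Let $\widehat\Sigma\subset\widehat M$ be one of its lifts. Then $e|\widehat\Sigma$ is a homeomorphism onto $\partial\widetilde Y$.

Take $\psi$ from Corollary \ref{c.equiv}, and let $h$ be the orbit equivalence from $\psi$ to the geodesic flow. Lifting a homotopy from the identity to $h$, we obtain a homeomorphism $\widehat h$ of $\widehat M$ that commutes with $\Gamma$ and is homotopic to the identity. The map
\[
\pi=e\circ\widehat h:\widehat M\to\partial\widetilde Y
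\]
is $\Gamma$-equivariant. Its fibers are the leaves of the lift $\mathcal F$ of the weak stable foliation of $\psi$. This foliation is $C^{1+\alpha}$ and transverse to $\widehat\Sigma$.

We claim that $\pi$ is a local homeomorphism on every smooth $(n-1)$-dimensional transversal to $\mathcal F$. Through $\widehat h$, the foliation $\mathcal F$ is topologically a product. So every point has arbitrarily small neighborhoods that meet each leaf in a path connected set. If such a neighborhood is contained in a foliation chart, two of its points on the same leaf lie on the same plaque. Thus $\pi$ is locally injective on transversals, and the claim follows from invariance of domain.

In particular $\pi_0=\pi|\widehat\Sigma$ is a covering map. It is homotopic to the homeomorphism $e|\widehat\Sigma$, so it has degree $\pm1$ and is a homeomorphism. Consider
\[
\Pi=\pi_0^{-1}\circ\pi:\widehat M\to\widehat\Sigma .
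\]
It sends each point to the unique point where its leaf meets $\widehat\Sigma$. Locally it is a projection along plaques followed by a holonomy of $\mathcal F$. It is therefore a $C^{1+\alpha}$ submersion. For $\gamma\in\Gamma$, equivariance gives
\[
\gamma_*:=\pi_0^{-1}\circ\gamma\circ\pi_0=\Pi\circ\gamma|\widehat\Sigma .
\]
Since $\gamma$ acts smoothly on $\widehat M$, the map $\gamma_*$ is $C^{1+\alpha}$, and so is its inverse $(\gamma^{-1})_*$. As $\widehat\Sigma$ is the unit sphere of a Euclidean space, $\pi_0^{-1}$ is the required conjugacy.

For the last assertion, let $\xi\in\widehat\Sigma$ and $t>0$, and denote the lifted flow by $\psi^t$ as well. Choose $\gamma\in\Gamma$ that takes $\psi^t(\xi)$ into a fixed compact subset of $\widehat M$. As $\Pi$ is constant along orbits, $\gamma_*=\Pi\circ\gamma\circ\psi^t$ on $\widehat\Sigma$. On the normal bundle of $\mathcal F$, the map $\psi^t$ expands exponentially and $\gamma$ is an isometry for a metric lifted from $M$. On the same bundle, $D\Pi$ has conorm bounded below over the compact set. Hence $\mm(D_\xi\gamma_*)>1$ for large $t$.
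\end{proof}

\end{document}
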